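\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Primitive hyperbolic automorphisms]{Primitive cohomologically hyperbolic automorphisms of projective manifolds}
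\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a primitive, cohomologically hyperbolic automorphism of a complex projective manifold is of one of two types. Either an iterate comes from an abelian variety, or the dimension is even, the two leading nef eigenclasses have a big sum, and a power of the first dynamical degree is a Salem number. The dimension is arbitrary and nothing is assumed about the canonical class. As an application, these automorphisms satisfy the Kawaguchi--Silverman conjecture.
\end{abstract}

\subjclass{14J50, 14E07, 32H50, 37P55}
\keywords{automorphism, dynamical degree, Kummer example, Seshadri constant}
\maketitle

\section{Introduction}

The ground field is $\C$, except in Corollary \ref{ksc}.

Zhang \cite{Zh} showed, using the minimal model program, that the dynamics of automorphisms of projective manifolds are assembled from three kinds of spaces: tori, weak Calabi--Yau manifolds and rationally connected manifolds. This leaves open which dynamics the last two kinds carry. We address this problem for the class of automorphisms considered in \cite[Theorem 1.3]{Zh}.

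Let $f$ be an automorphism of a projective manifold $X$ of dimension $n>0$, with dynamical degrees $d_0(f),\dots,d_n(f)$. It is \emph{cohomologically hyperbolic}, in the sense of Guedj, if one $d_k(f)$ is larger than all the others. It is \emph{primitive} if no iterate preserves a rational fibration whose base has dimension strictly between $0$ and $n$. It is \emph{Kummer} if $X$ is birational to a finite quotient of an abelian variety, in such a way that an iterate of $f$ is induced by an affine automorphism.

Primitive automorphisms of positive entropy are scarce. Those of Oguiso and Truong \cite{OT} on rational and Calabi--Yau threefolds are Kummer. Oguiso \cite{Og} found further examples in all even dimensions, coming from Hilbert schemes of surfaces. Lesieutre \cite{Les} proved strong constraints in dimension three. Torus quotients have also been characterized by the action of a large group of automorphisms; see \cite{CZ} and \cite{Zh3}. Our main result concerns a single automorphism.

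\begin{theorem}\label{main}
Let $X$ be a projective manifold of dimension $n$, and let $f\in\Aut(X)$ be primitive and cohomologically hyperbolic. Put $\lambda=d_1(f)$. Then at least one of the following holds.
\begin{itemize}
\item[(1)] $f$ is Kummer.
\item[(2)] $n$ is even, and there are nef classes $\theta_\pm$ with $f^*\theta_\pm=\lambda^{\pm1}\theta_\pm$ such that $\theta_++\theta_-$ is big. Moreover $d_k(f)=\lambda^{\min(k,n-k)}$ for all $k$, and a power of $\lambda$ is a Salem number.
\end{itemize}
\end{theorem}

As in \cite{Zh}, Salem numbers may be quadratic. Case (2) is the behaviour of automorphisms of positive entropy on surfaces and on hyperk\"ahler manifolds. Both cases occur on rational and on Calabi--Yau manifolds, by the examples above. Any departure from the numerical pattern (2) therefore forces a torus.

\begin{corollary}\label{odd}
Let $(X,f)$ be as in Theorem \ref{main}. Then $f$ is Kummer if $n$ is odd, or if $d_1(f)\ne d_1(f^{-1})$, or if $n\ge3$ and $d_2(f)\neq d_1(f)^2$.
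\end{corollary}

The first assertion below should be compared with \cite[Theorem 1.5]{Zh}, which treats threefolds and involves the unknown sets of dynamical degrees of Calabi--Yau and rationally connected manifolds.

\begin{corollary}\label{blocks}
Let $f$ be a cohomologically hyperbolic automorphism of a projective manifold of dimension $n$.
\begin{itemize}
\item[(1)] If $f$ is primitive, a power of $d_1(f)$ is a Salem number or the first dynamical degree of an automorphism of an abelian $n$-fold.
\item[(2)] In general, an iterate of $f$ has a positive-dimensional factor of one of the two types in Theorem \ref{main}.
\end{itemize}
\end{corollary}

The next result is the Kawaguchi--Silverman conjecture for our automorphisms.

\begin{corollary}\label{ksc}
Let $(X,f)$ be as in Theorem \ref{main} and defined over $\overline\Q$. Let $h\ge1$ be an ample height. If $x\in X(\overline\Q)$ has a Zariski dense forward orbit, then $\lim_k h(f^k(x))^{1/k}=d_1(f)$.
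\end{corollary}

Hyperbolicity is essential to our proof, and we leave the following open.

\begin{question}
Does the conclusion of Theorem \ref{main} hold for every primitive automorphism of positive entropy?
\end{question}

\begin{remark}
Here is the method. Let $A$ be ample and let $M$ be a leading nef eigenclass, of numerical dimension $\nu$. Rescale $A+tM$ to have volume about $1$. Primitivity keeps its Seshadri constant bounded below as $t\to\infty$. After a correction along periodic divisors, the second Chern number of the cotangent bundle is at most of order $t^{2\nu/n-1}$. If $\nu<n/2$, the manifold is thus almost flat in an algebraic sense, and we show that this forces $f$ to be Kummer.

Several ideas are borrowed. Lemma \ref{hyp} adapts the Hodge index arguments of Dinh--Sibony \cite{DS} and the quasi-nef sequences of Zhang \cite{Zh2}. Lemma \ref{gap} follows the method of Ein--K\"uchle--Lazarsfeld \cite{EKL}, Nakamaye \cite{Na} and Hwang--Keum \cite{HK}. The $\PP^1$-bundle over a self-product in \ref{two}, and the loss of rank along the diagonal used there, come from OpenAI's work on abundance \cite{OA}; a version with ordinary jets appears in \cite{LA}. We apply this idea to a flag bundle, and use no theorem from these two preprints.
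\end{remark}

\section{Preliminary results}

\begin{setup}\label{conv}{\bf Conventions and known facts.}

(1) Divisor classes are real. We write $y\le y'$ if $y'-y$ is pseudo-effective. For $M$ nef and $A$ ample, $\nu(M)$ is the largest $j$ with $M^jA^{n-j}>0$. The bundle $\PP(E)$ parametrizes quotients, $E\langle N\rangle$ is the formal twist of $E$ by a class $N$, and $s_2=c_1^2-c_2$. The irregularity is $q(X)$. For volumes, Fujita approximation, multiplier ideals and inequalities of Hodge type we refer to \cite{Laz}.

(2) A \emph{factor} of $f$ is a rational fibration with positive-dimensional base, preserved by an iterate. Taking the closure of the family of fibres in the Chow variety, and resolving equivariantly, we always arrange that the base is smooth and the induced map is an automorphism. An \emph{equivariant cover} is a finite extension of $\C(X)$ to which an iterate of $f$ extends. It has a smooth projective model on which that iterate is an automorphism, with unchanged dynamical degrees.

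(3) Let $f$ be cohomologically hyperbolic. By the product formula \cite{DN}, so is every factor, and neither the base nor the general fibre of a factor is a curve. In particular no iterate has a nonconstant rational eigenfunction. Hence $f$ has only finitely many periodic prime divisors \cite{Ca}, and a very general point has a Zariski dense orbit under every iterate \cite{AC}.

(4) A statement holds \emph{for moving curves} if it holds for all nonconstant maps $C\to X$ from smooth projective curves whose images are not contained in some fixed countable union of proper subvarieties. A class is pseudo-effective if and only if it is nonnegative on moving curves \cite{BDPP}.

(5) We use Langer's bound \cite[Theorem 3.3]{La} in the following form. Fix an ample $\Q$-divisor $P$, and let $\FF_k$ be torsion-free sheaves whose ranks grow at most polynomially in $k$. If the Harder--Narasimhan factors of $\FF_k$ have ranks $r_i$ and $P$-slopes $\mu_i$, then
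\[
h^0(\FF_k)\le \frac{P^n}{n!}\sum_i r_i\Big(\frac{\mu_i}{P^n}+O(\log k)\Big)_+^n .
\]

(6) Let $L$ be a big $\Q$-divisor on a $d$-fold and $z$ a very general point. Let $\Bs_z(s)$ be the intersection of the effective $\Q$-divisors $\Delta\sim_\Q L$ with $\mult_z\Delta>s$. The \emph{successive minima} $\eps_1\ge\dots\ge\eps_d>0$ of Ambro--Ito \cite{AI} are defined by the rule that $\Bs_z(s)$ has codimension $i$ at $z$ exactly when $\eps_{i+1}\le s<\eps_i$. Thus $\eps_1$ is the supremum of $\mult_z\Delta$, and $\eps_d$ is the Seshadri constant at $z$ if $L$ is semiample. By \cite{AI},
\[
\eps_1\cdots\eps_d\le\vol(L)\le d!\,\eps_1\cdots\eps_d .
\]
The differentiation lemma (\cite[Proposition 2.3]{EKL}, \cite{AI}) says that every such $\Delta$ has multiplicity at least $\mult_z\Delta-s$ along each component of $\Bs_z(s)$ through $z$.

(7) We use bend-and-break in two forms. Let $H$ be an ample $\Q$-divisor on an $n$-fold $X$. If $\eps_n(H)\ge2n$, then $K_X+H$ is pseudo-effective, by \cite{MM} and (4). Also $\mu_{\max,H}(T_X)\le 2nH^n/\eps_n(H)$. Indeed, a maximal destabilizing subsheaf of slope $\mu>0$ gives rational curves of degree at most $2nH^n/\mu$ through general points \cite{SB}.

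(8) For a reflexive sheaf $E$ on $X$ and an alteration $p$, put $p^\sharp E=(p^*(E^*))^*$. We blow up so that $p^*(E^*)$ modulo torsion is locally free. We say that $E\langle N\rangle$ has a \emph{nef lattice} if, for some $p$ and some Cartier divisor $N'$ with $p^*N-N'$ nef, $p^\sharp E(N')$ contains a nef vector bundle of full rank. It suffices to have the inclusion off the exceptional divisors. This follows from the negativity lemma, since $p^\sharp E$ is, locally over $X$, a subbundle of a trivial bundle.

(9) Let $\pi:Y\to X$ be a fibration of projective manifolds, $L$ a line bundle on $Y$ and $N$ a $\Q$-divisor on $X$. Suppose that $L+\pi^*N\sim_\Q\Delta\geq 0$, with $(Y,\Delta)$ klt over the generic point of $X$.
\begin{itemize}
\item[(a)] If $K_{Y/X}+L$ is globally generated on the generic fibre and $B$ is a big $\Q$-divisor on $X$, the stable base locus of $K_{Y/X}+L+\pi^*(N+B)$ does not dominate $X$.
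\item[(b)] If $Y=\PP(E)$ with $E$ of rank $r$, and $L=\OO(r+1)$, then $(E\otimes\det E)\langle N\rangle$ has a nef lattice, with $N'=p^*N$.
\end{itemize}
These are standard forms of the positivity theorems of Viehweg \cite{Vi} and Kawamata \cite{Ka}. After a finite cover making $N$ integral, $\pi_*(K_{Y/X}+L+\pi^*N)$ is generically a summand of the direct image of the relative canonical sheaf of a resolved cyclic cover along $\Delta$. This direct image is weakly positive, and it is locally free and nef after an alteration. The trace map gives the inclusion in (b).
\end{setup}

The first lemma says that, under hyperbolicity, invariant classes have degree zero for a suitable notion of degree.

\begin{lemma}\label{hyp}
Let $f$ be cohomologically hyperbolic, with every periodic prime divisor invariant. Let $M\neq0$ be nef with $f^*M=d_1(f)M$, let $A$ be ample, and let $0\le j\le\nu(M)$. Put $\alpha(y)=yM^jA^{n-j-1}$. There are a linear form $\gamma$ on $N^1(X)$ and $c>0$ such that:
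\begin{itemize}
\item[(1)] $\gamma$ vanishes on $f^*$-invariant classes, and also on $M$ if $j=\nu(M)$;
\item[(2)] $c^{-1}\alpha\le\gamma\le c\alpha$ on non-periodic prime divisors, and hence on the closed movable cone.
\end{itemize}
Moreover, an invariant pseudo-effective class is a nonnegative combination of periodic divisors.
\end{lemma}

\begin{proof}
We construct nonzero multilinear forms $\Theta_0=1,\Theta_1,\dots,\Theta_n$ on $N^1(X)$, each an eigenvector of $f^*$, with $\Theta_i$ a limit of products of $i$ ample classes. Let $W_i$ be the quotient of $N^1(X)$ by the kernel of $\Theta_i$. The closure of the image of the ample cone in $W_i$ is a proper cone. So it contains an eigenvector $\theta_{i+1}$ for the spectral radius $\rho_{i+1}$ of $f^*$ on $W_i$. Put $\Theta_{i+1}=\Theta_i\theta_{i+1}$. We take $\theta_1=\dots=\theta_j=M$.

We have $\rho_1\ge\dots\ge\rho_n$ and $d_i(f)\ge\rho_1\cdots\rho_i$. For $L$ ample, Siu's inequality gives
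\[
(L^{n-i}\Theta_i)(A^{n-i-1}\Theta_{i+1})\le n\,(L^{n-i-1}\Theta_{i+1})(LA^{n-i-1}\Theta_i).
\]
Hence $L^n=O(\prod_iLA^{n-i-1}\Theta_i)$. Taking $L=A+f^{k*}A$ shows that $\max_i d_i(f)\le\prod_i\max(1,\rho_i)$. If some $\rho_i$ were $1$, the maximum would be attained twice. So no $\rho_i$ equals $1$.

Next let $y\in W_j$ be invariant, with $y\Theta_j$ and $y^2\Theta_j$ nonnegative on ample classes. We claim that $y=0$. Otherwise take $i\geq j$ maximal with $y\Theta_i\ne0$. If $i=n-1$, then $\dim W_i=1$ and $\rho_n=1$. If $i<n-1$, then $y\theta_{i+1}\Theta_i=0$. For ample $H_1,\dots,H_{n-i-2}$, the Hodge index theorem shows that $y-b\theta_{i+1}$ lies in the kernel of $\Theta_iH_1\cdots H_{n-i-2}$ for some $b>0$. By symmetry of the forms, $b$ does not depend on the $H_l$. Thus $y=b\theta_{i+1}$ in $W_i$, and $\rho_{i+1}=1$. This proves the claim.

Let $\mathcal C\subset W_j$ be the closed cone spanned by the non-periodic prime divisors. The form $\alpha$ is positive on $\mathcal C\setminus0$. Let $y\in\mathcal C$ be invariant, and let $F$ be a prime divisor with nonzero class in $W_j$. Let $\tau(F)$ be the lower limit of the coefficient of $F$ in effective $\R$-divisors whose classes tend to $y$. It is zero for periodic $F$, by the definition of $\mathcal C$, and it is constant along orbits. If it were positive for a non-periodic $F$, then $\sum_{k\in\mathbb Z}\alpha(f^{k*}F)$ would converge. This is impossible, since no nonzero vector tends to $0$ under both a linear map and its inverse. So $\tau(F)=0$, and $yF\Theta_j$ is nonnegative on ample classes for every $F$. The same then holds for $y^2\Theta_j$, and $y=0$.

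Hence some linear form $\gamma$ on $W_j$ vanishes on the invariant vectors and is positive on $\mathcal C\setminus0$. It satisfies (1) and (2). The last assertion follows from the case $j=0$.
\end{proof}

A gap between successive minima produces a canonical fibration.

\begin{lemma}\label{gap}
Let $L$ be a big $\Q$-divisor on a projective manifold $Z$ of dimension $d$. Suppose that $\eps_i>2\Lambda\eps_{i+1}$, where $\Lambda\ge4$ and $0<i<d$. Then there is a rational fibration $\phi$ with base of dimension $i$, whose fibre $W_z$ through a very general point $z$ satisfies the following.
\begin{itemize}
\item[(1)] Every $g\in\Aut(Z)$ with $\Lambda L-g^*L$ $\Q$-effective preserves $\phi$.
\item[(2)] If $0\le\Delta\sim_\Q L$ and $\mult_z\Delta\ge\eps_1/2$, then $\mult_{W_z}\Delta\ge\eps_1/4$.
\item[(3)] Let $\pi:Z\to S$ be a fibration such that the stable base locus of $L$ does not dominate $S$. If the Seshadri constant of $L$ on a general fibre exceeds $\eps_d$, then $\pi(W_z)$ is not a point.
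\end{itemize}
\end{lemma}

\begin{proof}
Let $\eps_{i+1}<s<\eps_i/2$, and let $W_z$ be a component of $\Bs_z(s)$ through $z$ of codimension $i$. By \ref{conv}(6), a divisor of multiplicity $>2s$ at $z$ has multiplicity $>s$ at every $z'\in W_z$. Thus $\Bs_{z'}(s)\subset\Bs_z(2s)$. As $z'$ varies over very general points of $W_z$, any component of $\Bs_{z'}(s)$ through $z'$ sweeps out an irreducible subvariety of $\Bs_z(2s)$ containing $W_z$. Since $\Bs_z(2s)$ has codimension $i$ at $z$, this subvariety is $W_z$. So $\Bs_{z'}(s)=W_z$ near $z'$. The $W_z$ are therefore the fibres of a rational fibration, which does not depend on $s$.

Now take $s$ close to $\eps_{i+1}$. In (1) we have $g(W_z)\subset\Bs_{g(z)}(\Lambda s)$, so $g(W_z)=W_{g(z)}$. Assertion (2) is the differentiation lemma. For (3), choose a divisible $m$ such that members of $|mL|$ cut out $\Bs_z(s)$, and let $mH$ be the moving part of $|mL|$ on a resolution. A curve $C\not\subset W_z$ through $z$ has $HC\ge s\mult_zC$. If $W_z$ lay in a fibre of $\pi$, a curve $C\subset W_z$ would have $HC=LC$. The Seshadri constant of $H$ at $z$ would then exceed $\eps_d(L)$, which is absurd.
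\end{proof}

The next lemma restricts the factors of an extension of a primitive automorphism.

\begin{lemma}\label{bounded}
Let $f\in\Aut(X)$ be primitive, and let $\pi:(Y,g)\to(X,f)$ be an equivariant fibration with $q(Y)=0$. Suppose that some divisor $\xi$ on $Y$ is ample, and numerically equal to $g^*\xi$, on the general fibre $F$ of $\pi$. Let $\phi:Y\dashrightarrow Y'$ be a factor whose general fibre is not contracted by $\pi$. Then an iterate of $g$ fixes an ample line bundle on $Y'$.
\end{lemma}

\begin{proof}
Resolve $\phi$ equivariantly, and let $H$ be ample on $Y'$. The number $\phi^*(g^{k*}H)\,\xi^{\dim F-1}F$ does not depend on $k$. If the classes $g^{k*}H$, $k\geq0$, are unbounded, the cone of nef classes on $Y'$ whose pull-back is numerically trivial on $F$ is therefore nonzero. It contains an eigenvector $\theta$. The nef reduction of $\phi^*\theta$ (\cite{B+}; see \cite{Leh} for real classes) is $g$-invariant and contracts the general fibres of both $\pi$ and $\phi$. So it descends to an invariant fibration of $X$ with positive-dimensional fibres. By primitivity it is constant, and $\theta=0$, a contradiction. Thus the class of $H$ has a finite orbit. As $q(Y')=0$, the lemma follows.
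\end{proof}

A large Seshadri constant bounds the cotangent bundle from below.

\begin{lemma}\label{jets}
For $n\geq2$ there is an integer $c_0=c_0(n)$ with the following property. If $P$ is an ample $\Q$-divisor on a projective $n$-fold $X$ with $\eps_n(P)\ge4n$, then $\Omega_X((c_0+1)K_X)\langle c_0P\rangle$ has a nef lattice.
\end{lemma}

\begin{proof}
By \ref{conv}(7), $K_X+P/2$ is pseudo-effective. So $K_X+P$ is big and has a log terminal model \cite{BCHM}. On a common resolution $X'$, its nef part $H$ satisfies $K_{X'}H^{n-1}\le H^n$ and $H\ge P/2$. After a small perturbation, $H$ is ample, $K_X+P-H$ is $\Q$-effective, $K_{X'}H^{n-1}\le2H^n$ and $\eps_n(H)>n$. Then \ref{conv}(7) gives $\mu_{\max}(T_{X'})\le2H^n$, and so $\mu_{\max}(\Omega_{X'})\le2nH^n$.

For $m$ large and divisible, the jet bundle $J^m(mH)$ is generically generated by global sections. Hence, for every integer $a>0$,
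\[
\tbinom{m+n}{n}\,h^0(amH)\le\sum_{j=0}^m h^0\big(\Sym^j\Omega_{X'}((a+1)mH)\big).
\]
Let $r_j$ be the rank of the subsheaf generated by the sections in the $j$-th term. By \ref{conv}(5),
\[
\sum_jr_j\ge(1-o(1))\Big(\frac a{a+1+2n}\Big)^n\binom{m+n}n .
\]
Given $\delta>0$, there is thus $a=a(n,\delta)$ such that $r_j\ge(1-\delta)\operatorname{rank}\Sym^j\Omega_X$ for some $j\in[m/2,m]$. If $\delta=\delta(n)$ is small, a space of forms of degree $j$ with so small a codimension has base multiplicity less than $j/(n+1)$ at each point of $\PP^{n-1}$. So $(n+1)/j$ times a general member defines a divisor on $\PP(\Omega_X)$ which is klt over the generic point. After adding an effective divisor from $X$, its class is $\OO(n+1)+c_0(K_X+P)$, where $c_0=2(n+1)(a+1)$. Now apply \ref{conv}(9b).
\end{proof}

We shall bound second Chern numbers by the following inequality.

\begin{lemma}\label{surface}
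Let $E$ be a bundle of rank $r$ on a smooth projective surface, $H$ a nef class, and $a,\delta\ge0$. If $E\langle aH\rangle$ is nef and $E\langle\delta H\rangle$ has a nef lattice, then
\[
s_2(E\langle\delta H\rangle)\ge-ra\,c_1(E\langle\delta H\rangle)H.
\]
\end{lemma}

\begin{proof}
After an alteration and a blow-up of $\PP(E)$, the tautological class of $E\langle\delta H\rangle$ is $\beta=B+F$, with $B$ nef and $F$ effective and vertical. Thus $FH^2=0$. Since $\beta+aH$ is nef, the numbers $e_j=FB^j\beta^{r-1-j}H$ are nonnegative, and $FB^j\beta^{r-j}\ge-(r-j)ae_j$ for $j<r$. Also $\sum_{j<r}e_j=(\beta^r-B^r)H\le\beta^rH$. Hence $\beta^{r+1}=B^{r+1}+\sum_{j\le r}FB^j\beta^{r-j}\ge-ra\beta^rH$.
\end{proof}

The next lemma is a key step. It turns small Chern numbers into sections with a small twist, and its constants do not depend on the variety.

\begin{lemma}\label{reg}
Fix integers $n\ge3$ and $r,a\ge1$, and rational numbers $u,\delta\in(0,1)$. There is $\eta>0$ with the following property. Let $P$ be an ample $\Q$-divisor on a projective $n$-fold $X$, and divide all intersection numbers by $P^n$. Let $E$ be a bundle of rank $r$ with
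\[
\mu_{\max}(E)\le\eta,\qquad\mu_{\max}(E^*)\le\eta,\qquad s_2(E)P^{n-2}\ge-\eta .
\]
Suppose that $E(N)$ contains a nef bundle $\NN$ of rank $r$, with $aP-N$ ample. For $k$ large and divisible, put $\EE=(\Sym^kE)^*$ and $R=\operatorname{rank}\EE$.

Then there are an effective divisor $F$ with $FP^{n-1}\le\delta kR$, and at least $(1-\delta)R$ generically independent rational sections of $\EE(kuP)$, all of whose exterior products have poles bounded by $F$.
\end{lemma}

\begin{proof}
Write $\FF[v]=\FF(kvP)$. Implied constants depend only on $n,r,a$. Errors which tend to $0$ as $k\to\infty$ are absorbed in $O(\eta)$.

The bundle $\Sym^k\NN(-kN)[a]$ is globally generated. A choice of $R$ general sections gives
\[
\EE\subset\EE_1:=(\Sym^k\NN)^*(kN)\subset\OO[a]^{R}.
\]
Put $Q=\OO[a]^R/\EE$ and $Q_1=\EE_1/\EE$. The sheaves $Q$ and $Q/Q_1$ are pure of dimension $n-1$. Let $Z$ be the divisor of $\det(\NN\to E(N))$. Then $Q_1$ is an $\OO_{kZ}$-module, and $ZP^{n-1}\le r(a+1)$.

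Fix $\ell$, large and divisible and independent of $k$. General sections of $\ell P$ define a finite map $X\to\PP^n$, of degree $e$ say. Let $S$ be the inverse image of a very general plane. By the Mehta--Ramanathan theorem, $E|_S$ satisfies the same normalized slope bounds as $E$. Project to $\PP^{n-1}$ from a very general point of this plane, and denote by a bar the direct image of a sheaf supported on $Z\cup\operatorname{Supp}Q$. Thus $\overline Q$ is torsion-free, and $S$ lies over a very general line. Put $\kappa=k/\ell$, so that $[v]$ corresponds to $\OO(\kappa v)$. If the Harder--Narasimhan factors of $\overline Q$ have ranks $r_i$ and slopes $\mu_i$, let $\omega$ be the measure on $\R$ with mass $r_i/(Re\kappa)$ at $\mu_i/\kappa$.

\emph{Step 1.} For $v$ in a bounded range we claim that
\begin{equation}\label{convex}
\int(s+v)_+\,d\omega(s)\le\int_0^a(s+v)_+\,ds+O(\eta).
\end{equation}
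By Riemann--Roch on the line, $Re\kappa^2$ times the left side is at most
\[
h^0(S,Q[v])\le R\,h^0(S,\OO[a+v])-\chi(S,\EE[v])+h^2(S,\EE[v]).
\]
In units of $Re\kappa^2/2$ and up to $O(\eta)$, the three terms on the right are at most $(a+v)_+^2$, $-v^2$ and $(-v)_+^2$. For the second we use that $\operatorname{ch}_2(\EE)$ has leading term $Rk^2s_2(E)/(r(r+1))$. For the third we use duality and \ref{conv}(5). This proves \eqref{convex}.

\emph{Step 2.} We enclose the part of large slope in a small $\OO_X$-submodule. By duality and Serre vanishing, $H^1(S,\EE_1[-a-1])=0$. So $H^0(S,(Q/Q_1)[-a-1])=0$, and $\mu_{\max}(\overline{Q/Q_1})\le(a+1)\kappa$. Put $a_1=r(a+1)+2$. We have $H^1(S,\OO[a_1-1])=0$, and $H^2(S,\OO(-kZ)[a_1-1])=0$ for degree reasons. Hence $H^1(S,\OO_{kZ}[a_1-1])=0$, and $\mu_{\min}(\overline{\OO_{kZ}})\ge-a_1\kappa$.

Put $a_2=a+1+a_1$. Let $T\subset\overline Q$ be the Harder--Narasimhan piece with slopes $>a_2\kappa$. Then $T\subset\overline{Q_1}$. Let $Q_0\subset Q$ be the $\OO_X$-submodule generated by $T$. Its direct image is a quotient of $T\otimes\overline{\OO_{kZ}}$, so all its slopes exceed $(a+1)\kappa$. By \eqref{convex} with $v=-a$, its rank is $O(\eta)Re\kappa$. Thus the cycle $F$ of $Q_0$ satisfies $FP^{n-1}=O(\eta)kR$.

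\emph{Step 3.} Let $\EE'\subset\OO[a]^R$ be the inverse image of $Q_0$. A section of $\OO[a+u]^R$ lies in $\EE'[u]$ if its image in $(\overline Q/T)(\kappa u)$ vanishes. By \ref{conv}(5), the number of conditions is asymptotically at most
\[
\frac{Re\kappa^n}{(n-1)!}\int_{s\le a_2}(s+u)_+^{n-1}d\omega(s).
\]
Extend the integrand linearly beyond $a_2$. It becomes a positive combination, of bounded mass, of the functions $(s+v)_+$ with $-a_2\le v\le u$. So \eqref{convex} bounds the integral by $((a+u)^n-u^n)/n+O(\eta)$. Therefore
\[
h^0(\EE'[u])\ge\frac{Re\kappa^n}{n!}\,(u^n-O(\eta)).
\]
Let $\FF[u]$ be the subsheaf generated by these sections, and $R'$ its rank. All slopes of $\FF$ are at most $ka$. Every subsheaf of $\FF$ of rank $R''$ has degree at most $k\eta R''+FP^{n-1}$. So \ref{conv}(5) gives
\[
h^0(\EE'[u])\le\frac{e\kappa^n}{n!}\,(R'u^n+O(\eta)R).
\]
Hence $R'\ge(1-\delta)R$ for small $\eta$. Finally, $\bigwedge^j\EE'$ maps into $(\bigwedge^j\EE)(F)$ for every $j$.
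\end{proof}

The last two lemmas produce the abelian variety.

\begin{lemma}\label{alb}
Let $f$ be primitive and cohomologically hyperbolic. If an equivariant cover $X'$ has $q(X')>0$, then $f$ is Kummer.
\end{lemma}

\begin{proof}
Passing to the Galois closure and to an iterate, we may assume that $X'$ is Galois over $X$, with group $\Gamma$ normalized by $f$. The quotient by $\Gamma$ of the Albanese image of $X'$ is dominated equivariantly by $X$. By primitivity it has dimension $n$. So $X'$ has maximal Albanese dimension, and $\kappa(X')\ge0$. An iterate of $f$ acts trivially on the base of the Iitaka fibration \cite[Theorem 14.10]{Ue}, so $\kappa(X')=0$ by \ref{conv}(3). By Kawamata \cite{Ka}, $X'$ is birational to its Albanese variety, on which $\Gamma$ and $f$ act by affine maps.
\end{proof}

\begin{lemma}\label{line}
If a cohomologically hyperbolic $f\in\Aut(X)$ preserves a foliation $\FF$ of rank one, then some equivariant cover has positive irregularity.
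\end{lemma}

\begin{proof}
Suppose that all equivariant covers have $q=0$. We pass to iterates freely. If $K_\FF$ were not pseudo-effective, the leaves would be rational curves \cite{CP}, contrary to \ref{conv}(3). So $K_\FF$ is $\Q$-linearly equivalent to a combination of periodic divisors, by Lemma \ref{hyp}. After replacing $X$ by a cyclic cover, there is a rational vector field $v\ne0$ with $f_*v\in\C^*v$. It is regular on $U=X\setminus D$, where $D$ is the sum of the periodic prime divisors.

The components of $D$ are numerically independent, since a relation would give an eigenfunction. Let $A$ be ample. Lemma \ref{hyp} with $j=0$ shows that the zero divisor in $U$ of a section of $mA|_U$ has degree $O(m)$. So its poles along $D$ have order $O(m)$. Hence
\[
R_m:=H^0(U,mA)=H^0(X,mN),\qquad N=A+cD,
\]
for some integer $c$ and all $m$.

Consider the formal flow $\Phi_z=\exp(zv)$ on $U$. The products in $R_m\cdot\Phi_z^*R_m$ are sections of a formal deformation of $2mA|_U$. So they span a space of dimension at most $\dim R_{2m}$ over $\C((z))$. It follows that the Zariski closure of the graph of $\Phi_z$ in $(X\times X)_{\C((z))}$ has dimension $n$. Let $e_1,e_2$ be the degrees of its two projections. For a Fujita approximation $H$ of $N$, the Brunn--Minkowski inequality on this closure gives
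\[
(e_1^{1/n}+e_2^{1/n})^nH^n\le2^n\vol(N).
\]
Hence $e_1=e_2=1$, and $\Phi_z$ is birational. Since $\Phi_{z+z'}=\Phi_z\Phi_{z'}$, the Zariski closure of this family in the Chow variety carries a birational group law. By Weil's theorems \cite{We}, $v$ generates a Zariski dense one-parameter subgroup of a connected commutative algebraic group $G$, acting faithfully on a smooth projective model of $X$. This group is normalized by $f$. It is linear, because $q(X)=0$.

The unipotent part of $G$ has dimension at most one. If it is nontrivial, its orbits form an invariant fibration by curves, contrary to \ref{conv}(3). So $G$ is a torus. For a cocharacter $w$ and $y\in N^1(X)$, let $\psi_y(w)$ be the degree of $y$ on the completed general orbit map of $w$. For $y$ very ample, it is the width in the direction $w$ of the Newton polytope of a general orbit map of $G$. Thus the $\psi_y$ form a finite-dimensional $f$-stable space of even piecewise linear functions. Their loci of non-linearity span finitely many rational hyperplanes, permuted by $f$. These hyperplanes intersect only in $0$, since $\psi_A(w)>0$ for $w\ne0$. So an iterate of $f$ centralizes $G$. The orbits of a one-dimensional subtorus again contradict \ref{conv}(3).
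\end{proof}

\section{A criterion for Kummer automorphisms; the proofs}

The results of the Introduction will follow from the next statement.

\begin{theorem}\label{crit}
Let $f$ be a primitive, cohomologically hyperbolic automorphism of a projective manifold $X$ of dimension $n$. Suppose that there is a nef class $M\ne0$ with $f^*M=d_1(f)M$ and $\nu(M)<n/2$. Then $f$ is Kummer.
\end{theorem}

The proof occupies \ref{start}--\ref{two}. Put $\nu=\nu(M)$, and note that $n\ge3$. We may replace $f$ by an iterate and $X$ by an equivariant blow-up. By Lemma \ref{alb} we may assume that $q(X)=0$.

\begin{setup}\label{start}{\bf The flag bundle and the polarizations.}
In the frame bundle of $T_X$, choose an irreducible periodic closed subvariety $\mathcal P$ dominating $X$, of minimal dimension. We may assume that it is invariant. Let $G\subset GL_n$ be its stabilizer. If $\mathcal P\cap\mathcal Pg$ meets the fibre over a point with dense orbit, it dominates $X$, and so $g\in G$. Thus $\mathcal P$ is a $G$-torsor over a dense invariant open set $U$.

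If $G^0$ is solvable, it fixes a line, and $f$ preserves a foliation of rank one on the cover $\mathcal P/G^0$. Then Lemmas \ref{line} and \ref{alb} finish the proof. So \emph{we assume that $G^0$ is not solvable, and seek a contradiction.}

Let $\g\subset\mathcal End(T_U)$ be the adjoint bundle. Let $Y_U\to U$ be the bundle of its Borel subalgebras, of relative dimension $a>0$. Its relative tangent bundle is a quotient of $\g$. So $Y_U\subset\PP(\bigwedge^a\g)$, and $\OO(1)$ restricts to $-K_{Y_U/U}$.

After shrinking $U$ and blowing up, we may assume the following. The complement $D=X\setminus U$ is a simple normal crossing divisor, consisting of all periodic prime divisors, each of them invariant. The bundle $\g$ extends to an equivariant bundle on $X$. The closure of $Y_U$ in $\PP(\bigwedge^a\g)$ is flat over $X$. Let $\pi:Y\to X$ be an equivariant resolution of this closure, and put $\xi=\OO(1)$ and $d=\dim Y$. Then $q(Y)=0$. Since $G$ is transitive on Borel subalgebras, the minimality of $\mathcal P$ gives:
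\begin{equation}\label{min}
\text{no proper periodic subvariety of $Y$ dominates $X$.}
\end{equation}

Fix an ample divisor $A$. For integers $t\to\infty$, put
\[
b_t=t^{\nu/n},\qquad P_t=(A+tM)/b_t .
\]
We make $P_t$ rational by adding an ample class too small to affect any estimate below. From now on, $c$ and $\Lambda$ denote large constants independent of $t$, which may change from line to line.

We have $c^{-1}\le P_t^n\le c$, and $\Lambda P_t-(f^{\pm1})^*P_t$ is ample. By Lemma \ref{gap} and primitivity, the successive minima of $P_t$ have bounded ratios. So $\eps_n(P_t)\ge c^{-1}$ by \ref{conv}(6). Put $V=\Omega_X((c_0+1)K_X)$. By Lemma \ref{jets},
\begin{equation}\label{lattice}
V\langle cP_t\rangle\ \text{ has a nef lattice }\NN_t .
\end{equation}
Let $\alpha$ and $\gamma$ be as in Lemma \ref{hyp}, with $j=\nu$. Call a component $D_i$ of $D$ \emph{horizontal} if $\alpha(D_i)>0$.
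\end{setup}

We first modify $V$ along the horizontal components, so that its Chern numbers become small.

\begin{claim}\label{flat}
For each $t$ there are a finite smooth cover $p:\tilde X\to X$ and a reflexive sheaf $E$ with $p^*V(-cp^*D)\subset E\subset p^*V(cp^*D)$, such that $E\langle cp^*P_t\rangle$ has a nef lattice and
\[
\mu_{\max}(E),\ \mu_{\max}(E^*)\le c\,b_t/t,\qquad s_2(E)(p^*P_t)^{n-2}\ge-c\,b_t^2/t .
\]
Here slopes refer to $p^*P_t$, and intersection numbers are divided by $\deg p$.
\end{claim}

\begin{proof}
Replacing $\NN_t$ by the sum of its conjugates on a Galois alteration, we may assume that it is Galois stable. Let $K_i$ be the completion of $\C(X)$ along a horizontal $D_i$. By tame descent, $\NN_t$ is induced at $D_i$ by an ultrametric norm $\varphi_{t,i}$ on $V\otimes K_i$.

For $s\ge t$, the sum $\NN_t(cP_s)+\NN_s(cP_t)$ on a common alteration is a nef lattice of $V\langle cP_t+cP_s\rangle$. Let $Z_{t,s}$ be the direct image on $X$ of its determinant divisor, divided by the degree of the alteration. Let $Z^h_{t,s}$ be the part of it supported on the horizontal $D_i$. The class
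\[
y=c_1(V)+nc(P_t+P_s)-Z_{t,s}
\]
is the direct image of a nef class, so it lies in the closed movable cone. As $\gamma$ kills $c_1(V)$ and $M$, we have $\gamma(y)+\gamma(Z_{t,s})=O(1/b_t)$, and both terms are nonnegative. By Lemma \ref{hyp}(2), $\alpha(y)$ and $\alpha(Z_{t,s}-Z^h_{t,s})$ are $O(1/b_t)$. Hence
\begin{equation}\label{colength}
\alpha(Z^h_{t,s})=\alpha(c_1(V))+O(1/b_t).
\end{equation}
Compare this for the pairs $(t,t)$, $(s,s)$ and $(t,s)$. We find that $\NN_t$ and $\NN_s$ both have normalized colength $O(1/b_t)$ in their sum along each horizontal $D_i$. So $|\log(\varphi_{t,i}/\varphi_{s,i})|=O(1/b_t)$ uniformly, and the norms converge at this rate.

A norm over a complete discretely valued field has an orthogonal basis. By weak approximation, a single basis $e_1,\dots,e_n$ of rational sections of $V$ is orthogonal for all the limit norms. The limit at $D_i$ is then described by real weights $w^0_{ij}$: formally, the unit ball is spanned by the $x_i^{w^0_{ij}}e_j$, where $x_i$ is a uniformizer. Choose rational $w_{ij}$ within $1/t$ of $w^0_{ij}$, and a Kawamata cover $p$ on which the $w_{ij}D_i$ become integral. Let $E$ be the reflexive sheaf which is spanned by the $x_i^{w_{ij}}e_j$ over the generic point of each horizontal $D_i$, and equals $p^*V$ off these divisors. We omit $p^*$ from the notation. This sheaf has three properties.
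\begin{itemize}
\item[(i)] The class $c_1(E)$ is bounded, and $\alpha(c_1(E))=O(1/t)$ by \eqref{colength}.
\item[(ii)] $E\langle cA\rangle$ receives a map from a nef $\Q$-twisted bundle which is surjective in codimension one. Indeed, $E$ is generated in codimension one by $V(-cD)$, by the subsheaf of $V$ vanishing to a fixed order along the horizontal $D_i$, and by the line bundles $\OO(-H_0-\sum_iw_{ij}D_i)\,e_j$. Here $H_0$ is a fixed divisor bounding the other poles of the $e_j$.
\item[(iii)] $E\langle c(P_s+A/t)\rangle$ has a nef lattice for every $s\ge t$. It is obtained by twisting $\NN_s$ down by $O(1/b_s+1/t)$ times the horizontal $D_i$; see \ref{conv}(8).
\end{itemize}
With $s=t$, (iii) gives the required lattice. With $b_s\ge t$, it gives a nef lattice of $E\langle(c/t)H\rangle$, where $H=A+sM$.

Let $\FF$ be a torsion-free quotient of $E$. The last lattice shows that $\alpha(c_1(\FF))\ge-c/t$. By (ii), $c_1(\FF)M^jA^{n-1-j}\ge-c$ for $j<\nu$. So $c_1(\FF)(A+tM)^{n-1}\ge-ct^{\nu-1}$. Together with (i), this gives the slope bounds.

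On a general complete intersection surface, $E$ is locally free and $E\langle cA\rangle$ is nef, by (ii). Thus $s_2(E)M^jA^{n-2-j}\ge-c$ for all $j$. Now apply Lemma \ref{surface}, with the above $H$ and $\delta=c/t$, on surfaces whose normalized classes tend to $M^\nu A^{n-2-\nu}$. Since $M^{\nu+1}\equiv0$, property (i) gives $s_2(E)M^\nu A^{n-2-\nu}\ge-c/t$. Hence $s_2(E)(A+tM)^{n-2}\ge-ct^{\nu-1}$, as required.
\end{proof}

The hypothesis $\nu<n/2$ says precisely that $b_t^2/t\to0$. We can therefore apply Lemma \ref{reg}.

\begin{claim}\label{small}
There are big $\Q$-divisors $B_t$ on $X$ such that $\vol(B_t)\to0$, the classes $\Lambda B_t-(f^{\pm1})^*B_t$ are big, $D\le B_t$ and $\pi_*(\xi^{a+1})\le B_t$. Moreover, for moving curves $C$, all Harder--Narasimhan slopes of $\Omega_X|_C$ and $\g|_C$ are at most $B_tC$ in absolute value.
\end{claim}

\begin{proof}
Define a linear form on $N^1(X)$ by
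\[
\deg_t(y)=b_t^{1-n}\Big(t^\nu\gamma(y)+\sum_{j<\nu}t^j\,yM^jA^{n-1-j}\Big).
\]
It is positive on nonzero pseudo-effective classes, and at most $c\,yP_t^{n-1}$ on them. It is comparable with $yP_t^{n-1}$ on non-periodic prime divisors and on movable classes. For a fixed invariant class it is $O(b_t/t)$. Consequently, for $y$ pseudo-effective,
\begin{equation}\label{deg}
\vol(y)\le c\deg_t(y)^n,\qquad\deg_t((f^{\pm1})^*y)\le\Lambda\deg_t(y).
\end{equation}
Call a sequence of pseudo-effective classes $y_t$ \emph{negligible} if $\deg_t(y_t)\to0$. The constant sequence $D$ is negligible. If $y$ is invariant and $y\le y_t$ with $y_t$ negligible, then $y_t-y$ is negligible too. So an invariant class which is bounded on one side by a negligible sequence is so bounded on both sides.

We first bound $\mu_{\max}(V|_C)$. Fix a small rational $\delta>0$ and let $t$ be large. Pass to an alteration $p$ carrying the nef lattice of Claim \ref{flat}, and perturb $p^*P_t$ to an ample class. Apply Lemma \ref{reg} with the parameters $\delta$ and $\delta^n/4$ in place of $u$ and $\delta$. We obtain at least $(1-\delta^n/4)R$ generically independent rational sections of the pull-back of
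\[
(\Sym^kV)^*(2k\delta P_t+kcD).
\]
Off the exceptional divisors, their exterior products have poles bounded by $F$. The divisor $F'=p_*F/\deg p$ satisfies $F'P_t^{n-1}\le c\delta^nkR$.

Let $C$ be a moving curve, and let $\sigma_1\ge\dots\ge\sigma_n$ be the slopes of $V^*|_C$. By \eqref{lattice}, $\sigma_1\le cP_tC$. Let $W$ be the Harder--Narasimhan quotient of $(\Sym^kV)^*|_C$ with slopes at most $k((1-\delta)\sigma_n+\delta\sigma_1)$. Counting monomials gives $\operatorname{rank}W\ge\delta^{n-1}R/2$. Put $j=\lfloor\delta^{n-1}R/4\rfloor$. On each sheet of $p$ over $C$, some $j$ of our sections have independent images in $W$. Multiply the corresponding exterior products over all the sheets. After a twist by $p_*F$, the result is regular on the normalization of $X$ in the Galois closure. Over $C$ it has nonzero image in the corresponding twist of $(\bigwedge^jW)^{\otimes\deg p}$. Therefore
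\[
(1-\delta)\sigma_n+\delta\sigma_1+\Big(2\delta P_t+cD+\frac{F'}{jk}\Big)C\ge0 .
\]
Letting $\delta$ tend to $0$ slowly with $t$, we get a negligible sequence $y_t$ with $\mu_{\max}(V|_C)=-\sigma_n\le y_tC$ for moving curves.

In particular $c_1(V)\le ny_t$. So $\pm K_X$, and all slopes of $\Omega_X|_C$, are bounded by a negligible sequence. Since $\g\subset\mathcal End(T_X)(cD)$, the same holds for $\mu_{\max}(\g|_C)$, then for $\pm c_1(\g)$, and then for all slopes of $\g|_C$. Thus $\xi$ becomes nef over moving curves after adding a negligible sequence. So the invariant class $\pi_*(\xi^{a+1})$ is bounded below, hence also above.

Let $y_t$ now be a negligible sequence of big classes giving all these bounds, with $D\le y_t$. By \eqref{deg}, $y_t'=\sum_{k\in\mathbb Z}(2\Lambda)^{-|k|}f^{k*}y_t$ converges and is negligible. Also $(f^{\pm1})^*y_t'\le2\Lambda y_t'$. Take a rational $B_t$ with $y_t'\le B_t\le2y_t'$, and enlarge $\Lambda$.
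\end{proof}

We transfer these bounds to the flag bundle. Write $B$ for $B_t$ and for its pull-back to $Y$.

\begin{claim}\label{onY}
For large $t$ there is a big $\Q$-divisor $N=N_t$ on $Y$, equal to $2\xi$ on the fibres of $\pi$, with the following properties.
\begin{itemize}
\item[(1)] $\pm\xi\le N/2$, the classes $\Lambda N-(f^{\pm1})^*N$ are big, and the stable base loci of $N$ and $N\pm\xi$ do not dominate $X$.
\item[(2)] $\mu_{\max}(\Omega_Y|_C)\le cNC$ for moving curves $C$ on $Y$.
\item[(3)] $\vol(N)\to0$ as $t\to\infty$.
\item[(4)] $\eps_1(N)\le c\vol(N)^{1/d}$.
\end{itemize}
\end{claim}

\begin{proof}
By Claim \ref{small} and \ref{conv}(4), $\xi+aB$ is pseudo-effective. So $\xi+sB$ is big for $s>a$. Let $J_s$ be the restriction to the generic fibre of $\pi$ of the asymptotic multiplier ideal of $3(\xi+sB)$. These ideals increase with $s$, and $(f^{\pm1})^*J_s\subset J_{\Lambda s}$. By Nadel vanishing and Castelnuovo--Mumford regularity, $J_s(K+(a+4)\xi)$ is globally generated on the generic fibre. So the length of the chain is bounded independently of $t$, and $J_s=J_{\Lambda s}$ for some $s\le c$. This ideal is invariant, hence trivial by \eqref{min}.

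Now apply \ref{conv}(9a) with $L=3\xi$. As $K_{Y/X}+\xi$ is supported over $D$, there is a constant $c_1$ such that the stable base locus of $\xi+c_1B$ does not dominate $X$. Put $N=2\xi+6c_1B$, with $c_1>a$. Then (1) holds. Assertion (2) follows from Claim \ref{small}, because $\Omega_{Y/X}\subset\pi^*\g^*$ over $U$.

For (3), let $H$ be a Fujita approximation of $N$ equal to $2\xi$ on general fibres, with $H^d\ge\vol(N)/2$. Let $H_X$ be one of $B$, with $H_X^n\ge\vol(B)/2$ and $BH_X^{n-1}\le2\vol(B)$; see \cite{BDPP}. Put $e_i=H^{a+i}H_X^{n-i}$ on a common model. Then $e_0\ge\vol(B)/2$. The class $N$ is nef over moving curves of $X$. So, by the flatness in \ref{start},
\[
e_1\le\pi_*(N^{a+1})H_X^{n-1}\le c\vol(B).
\]
By log-concavity, $H^d=e_n\le e_1^n/e_0^{n-1}\le c\vol(B)$.

Suppose that the minima of $N$ have a gap as in Lemma \ref{gap}. We obtain a factor $\phi:Y\dashrightarrow Y'$. By (1), (3) and Lemma \ref{gap}(3), its fibres are not contracted by $\pi$. By Lemma \ref{bounded}, an iterate of $f$ fixes an ample line bundle on $Y'$. Taking an eigensection, we see that it preserves an effective ample divisor. By primitivity, $\phi$ is not constant on the general fibre of $\pi$. So the inverse image of that divisor dominates $X$, contrary to \eqref{min}. Hence there is no gap, and (4) follows from \ref{conv}(6).
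\end{proof}

\begin{setup}\label{two}{\bf End of the proof of Theorem \ref{crit}.}
Let $q$ be the integer part of $\vol(N)^{-1/d}$, so that $q\to\infty$. Put $H=qN$. Then $c^{-1}\le\vol(H)\le1$ and $\eps_1(H)\le c$. Subscripts $1,2$ will denote pull-backs from the factors of $Y\times Y$. Let
\[
Z=\PP(\OO\oplus\OO(\xi_1-\xi_2))\to Y\times Y,\qquad L=H_1+H_2+qS,
\]
where $S\in|\OO_Z(1)|$ is given by the summand $\OO$. The complement $Z^\circ$ of the two natural sections is a $\Gm$-torsor. The maps $f\times1$ and $1\times f$ lift to automorphisms $f_1,f_2$ of $Z$ commuting with $\Gm$, and $\Lambda L-f_i^*L$ is $\Q$-effective. We have
\begin{equation}\label{weights}
H^0(Z,mL)=\bigoplus_{j=0}^{qm}H^0(mH+j\xi)\otimes H^0(mH-j\xi).
\end{equation}
So $c^{-1}q\le\vol(L)\le cq$, by Claim \ref{onY}(1). We shall prove that
\begin{equation}\label{width}
\eps_1(L)\ge c^{-1}q^{1/(d+1)}.
\end{equation}

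Over the diagonal, $Z^\circ$ is the union of copies $Y_\tau$ of $Y$, with $\tau\in\C^*$. We have $L|_{Y_\tau}=2H$, and the conormal bundle of $Y_\tau$ is an extension of $\OO$ and $\Omega_Y$. Let $m$ be large and divisible. Apply \ref{conv}(5) on a Fujita approximation of $H$, using Claim \ref{onY}(2). It gives
\[
h^0(\Sym^j\Omega_Y(2mH))\le c(j+1)^{d-1}m^d\qquad(j\le qm).
\]
So vanishing to order $k\le qm$ along $Y_\tau$ imposes at most $ck^{d+1}m^d$ conditions. On the other hand, $h:=h^0(mL)\ge c^{-1}qm^{2d+1}$. Hence, for each $\tau$, a subspace of dimension at least $h/2$ vanishes along $Y_\tau$ to order
\[
k_0=\lfloor c^{-1}q^{1/(d+1)}m\rfloor .
\]

Let $y\in Y$ be very general. Since $\eps_1(H)\le c$, duality \cite{BDPP} on the blow-up of $y$ gives a curve $C\to Y$, passing through a very general point, with $HC\le c\deg\mathfrak d$. Here $\mathfrak d\ne0$ is the scheme-theoretic inverse image of $y$. For large $\ell$, choose a rational section of $\ell\xi|_C$ which equals $1$ along $\mathfrak d$, in a trivialization of $\xi$ at $y$, and has at most $\ell|\xi C|+O_C(1)$ zeros and poles. Its $\ell$-th root lifts $C\times\{y\}$ to a curve $C'\to Z$. If $\mathfrak d'$ is the pull-back of $\mathfrak d$, then
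\[
LC'\le c\deg\mathfrak d',\qquad\mu_{\max}(\Omega_Z|_{C'})\le(c/q)\deg\mathfrak d' .
\]
For the second bound, note that $\Omega_Z$ is contained in the logarithmic cotangent bundle along the two sections, which is an extension of $\OO$ and $\Omega_{Y\times Y}$. Each point of $\mathfrak d'$ maps to a point of some $Y_\tau$, and the ideal of that point pulls back locally into $\OO(-\mathfrak d')$.

Put $T=\lceil\eps_1(L)m\rceil$, and suppose that $T\le k_0/2$. The jet map
\[
H^0(Z,mL)\otimes\OO_{C'}\to J^T(mL)|_{C'}
\]
is injective, since the $\Gm$-translates of $C'$ pass through very general points of $Z$. At each point of $\mathfrak d'$, a subspace of dimension at least $h/2$ maps to sections vanishing locally on $(k_0-T)\mathfrak d'$. So the saturation of the image has slope at least $(k_0/4)\deg\mathfrak d'$. But the filtration of the jet bundle by the $\Sym^j\Omega_Z(mL)$ bounds this slope by $c(m+T/q)\deg\mathfrak d'$. This is impossible for large $q$, and \eqref{width} follows.

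Since $\eps_{2d+1}(L)\le(cq)^{1/(2d+1)}$, the minima of $L$ have a gap as in Lemma \ref{gap} once $t$ is large. We get a fibration $\phi:Z\dashrightarrow Z'$ preserved by $f_1$, $f_2$ and $\Gm$. Let $W$ be its very general fibre.

First, $\Gm$ acts nontrivially on $Z'$. Otherwise $W$ is $\Gm$-stable. By Lemma \ref{gap}(2), a nonzero section in a single summand of \eqref{weights} then vanishes to order at least $m\eps_1(L)/4$ at a very general point of $Y\times Y$. But such orders are at most $cm$, because $\eps_1(H)\le c$. This contradicts \eqref{width}.

Second, $W$ is not contracted by $Z\to X\times X$. Indeed, the stable base locus of $L$ does not dominate $X\times X$, by Claim \ref{onY}(1). On a general fibre, $L$ is $q$ times an ample and globally generated divisor. So Lemma \ref{gap}(3) applies. By symmetry we may assume that $W$ is not contracted by the first projection $Z\to X$.

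By Lemma \ref{bounded}, an iterate $g$ of $f_1$ fixes a very ample line bundle on $Z'$, which we may take to be $\Gm$-linearized. Its space of sections has at least two $\Gm$-weights, and $g$ has an eigenvector in each weight space. The quotient of two such eigenvectors is an eigenfunction of $g$ on $Z$ with nonzero weight. Restrict it over a general slice $Y\times\{y\}$. We obtain a rational section of $j\xi$ on $Y$, with $j\ne0$, whose divisor is periodic. Since $\xi$ is ample on the fibres of $\pi$ and $a>0$, a component of this divisor dominates $X$. This contradicts \eqref{min}, and Theorem \ref{crit} is proved. \qed
\end{setup}

\begin{setup}{\bf Proof of Theorem \ref{main}.}
Suppose that $f$ is not Kummer. Put $\lambda'=d_1(f^{-1})$. Choose nonzero nef classes with $f^*\theta_+=\lambda\theta_+$ and $f^*\theta_-=\theta_-/\lambda'$. By Theorem \ref{crit} for $f$ and $f^{-1}$, both have numerical dimension at least $n/2$. The first $\nu(\theta_+)$ of the ratios $d_k/d_{k-1}$ equal $\lambda>1$, and the last $\nu(\theta_-)$ equal $1/\lambda'<1$. So $n=2m$ and $\nu(\theta_\pm)=m$. As $d_n=1$, we get $\lambda'=\lambda$ and the formula for $d_k$.

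If $\theta_+^i\theta_-^{j-1}$ and $\theta_+^{i-1}\theta_-^j$ are nonzero and $i+j\le n$, then $\theta_+^i\theta_-^j\ne0$, because the two eigenvalues differ \cite[Lemme 4.4]{DS}. By induction $\theta_+^m\theta_-^m>0$. So $\theta=\theta_++\theta_-$ is big.

Suppose that $f^*$ has an eigenvalue on $N^1(X)_\C$ whose modulus is not $1$ or $\lambda^{\pm1}$. The components of $\theta^{n-1}$ have eigenvalues $\lambda^{\pm1}$, and those of $\theta^{n-2}$ have eigenvalues among $1,\lambda^{\pm2}$. So the real and imaginary parts $y$ of an eigenvector satisfy $y\theta^{n-1}=y^2\theta^{n-2}=0$. By the Hodge index theorem, $y\theta^{n-2}\equiv0$. Hu and Xiao \cite[Theorem A]{HX} show that, for $\theta$ nef and big, the kernel of $\theta^{n-2}$ on $N^1(X)$ is spanned by the prime divisors in it. These are finite in number and are permuted by $f$. So the eigenvalue is a root of unity, a contradiction.

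Thus all conjugates of the algebraic unit $\lambda$ have modulus $1$ or $\lambda^{\pm1}$. Those of modulus $\lambda$ differ from $\lambda$ by roots of unity \cite{Bo}. A suitable power of $\lambda$ therefore has exactly one conjugate outside the unit circle, and hence exactly one inside. Its square is a Salem number. \qed
\end{setup}

\begin{setup}{\bf Proofs of Corollaries \ref{odd}--\ref{ksc}.}
Corollary \ref{odd} and Corollary \ref{blocks}(1) are immediate. A factor of minimal dimension is primitive and cohomologically hyperbolic, by \ref{conv}(2) and (3). This gives Corollary \ref{blocks}(2).

In Corollary \ref{ksc}, the limit is known to exist and to be at most $\lambda$; see \cite{LS}. Suppose first that $f$ is Kummer. The cover of $X$ which is birational to an abelian variety is branched only along periodic divisors. So it is defined over $\overline\Q$, together with its Albanese map. For dense orbits the limit is unchanged by generically finite equivariant morphisms. The result then follows from Silverman's theorem for abelian varieties \cite{Si}.

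Otherwise we are in case (2), and $q(X)=0$ by Lemma \ref{alb}. We use Kawaguchi's argument, as in \cite{LS}. Let $\hat h_\pm$ be the canonical heights of $\theta_\pm$. Their sum is a height for a big class, so by Northcott's theorem it is unbounded above on a dense orbit. Its value at $f^k(x)$ is $\lambda^k\hat h_+(x)+\lambda^{-k}\hat h_-(x)$. Hence $\hat h_+(x)>0$, and the limit is $\lambda$. \qed
\end{setup}

\begin{thebibliography}{BCHM}

\bibitem[AI]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[AC]{AC} E. Amerik and F. Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. 4 (2008).

\bibitem[B+]{B+} T. Bauer et al., \emph{A reduction map for nef line bundles}, in: Complex Geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

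\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Bo]{Bo} D. Boyd, \emph{Irreducible polynomials with many roots of maximal modulus}, Acta Arith. 68 (1994).

\bibitem[CP]{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[Ca]{Ca} S. Cantat, \emph{Invariant hypersurfaces of endomorphisms of projective varieties}, C. R. Math. Acad. Sci. Paris 348 (2010).

\bibitem[CZ]{CZ} S. Cantat and A. Zeghib, \emph{Holomorphic actions, Kummer examples, and Zimmer program}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[DN]{DN} T.-C. Dinh and V.-A. Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).

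\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, \emph{Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. 123 (2004).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[HX]{HX} J. Hu and J. Xiao, \emph{Numerical characterization of the hard Lefschetz classes of dimension two, I}, arXiv:2309.05008.

\bibitem[HK]{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[La]{La} A. Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. 124 (2004).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[Leh]{Leh} B. Lehmann, \emph{Numerical triviality and pseudo-effective divisors}, J. Reine Angew. Math. 695 (2014).

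\bibitem[Les]{Les} J. Lesieutre, \emph{Some constraints on positive entropy automorphisms of smooth threefolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[LS]{LS} J. Lesieutre and M. Satriano, \emph{Canonical heights on hyper-K\"ahler varieties and the Kawaguchi--Silverman conjecture}, Int. Math. Res. Not. (2021).

\bibitem[LA]{LA} \emph{Log abundance via pluricanonical nonvanishing}, preprint, arXiv:2612.25116.

\bibitem[MM]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem[Na]{Na} M. Nakamaye, \emph{Seshadri constants and the geometry of surfaces}, J. Reine Angew. Math. 564 (2003).

\bibitem[Og]{Og} K. Oguiso, \emph{Pisot units, Salem numbers, and higher dimensional projective manifolds with primitive automorphisms of positive entropy}, Int. Math. Res. Not. (2019).

\bibitem[OT]{OT} K. Oguiso and T. T. Truong, \emph{Explicit examples of rational and Calabi--Yau threefolds with primitive automorphisms of positive entropy}, J. Math. Sci. Univ. Tokyo 22 (2015).

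\bibitem[OA]{OA} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.

\bibitem[SB]{SB} N. Shepherd-Barron, \emph{Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds}, Ast\'erisque 211 (1992).

\bibitem[Si]{Si} J. Silverman, \emph{Arithmetic and dynamical degrees on abelian varieties}, J. Th\'eor. Nombres Bordeaux 29 (2017).

\bibitem[Ue]{Ue} K. Ueno, \emph{Classification Theory of Algebraic Varieties and Compact Complex Spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem[Vi]{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).

\bibitem[We]{We} A. Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. 77 (1955).

\bibitem[Zh1]{Zh} D.-Q. Zhang, \emph{Dynamics of automorphisms on projective complex manifolds}, J. Differential Geom. 82 (2009); arXiv:0810.4675.

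\bibitem[Zh2]{Zh2} D.-Q. Zhang, \emph{A theorem of Tits type for compact K\"ahler manifolds}, Invent. Math. 176 (2009).

\bibitem[Zh3]{Zh3} D.-Q. Zhang, \emph{$n$-dimensional projective varieties with the action of an abelian group of rank $n-1$}, Trans. Amer. Math. Soc. 368 (2016).

\end{thebibliography}

\end{document}
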